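\documentclass[a4paper]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\supp}{supp}
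\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\fl}{fluct}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Planar Coulomb gases: fluctuations and correlations\\ near a hard wall at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the planar Coulomb gas at any inverse temperature $\beta>0$, pushed against smooth hard walls of arbitrary shape, so that a positive fraction of the $n$ particles condenses on the walls. No symmetry is assumed, and the droplet may have any finite topology.

We prove that smooth linear statistics are asymptotically the sum of a Gaussian variable and an independent discrete Gaussian variable, with a polynomial error bound. The mean has a term of order $\log n$, which changes sign at $\beta=4$, and it is explicit up to one universal constant $\kappa(\beta)$. As a consequence we obtain, in smoothed form and for every $\beta$, the long-range correlations along the wall predicted by Jancovici. When the droplet is disconnected they are corrected by an oscillating theta function.
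\end{abstract}

\section{Introduction: a plasma pushed against a wall}

A two-dimensional one-component plasma screens charges well in its bulk, but poorly at its boundary. Jancovici \cite{J1} found at the solvable value $\beta=2$ that the pair correlation along a wall falls off like the inverse square of the distance. He later explained this by macroscopic electrostatics \cite{J2}, see also \cite{FJ}. If the plasma responds to outside charges like a conductor, then at every $\beta$ the truncated correlation of the surface charge should behave like
\begin{equation}\label{janco}
-\frac{1}{2\pi^2\beta\,|z-w|^2}
\end{equation}
at small macroscopic distances. The argument takes the conducting behaviour as a hypothesis.

\medskip This paper is about the \emph{pushed phase}, in which the wall cuts into the region that the gas would otherwise fill. The equilibrium measure then has a singular part on the wall. Two media are in contact: a bulk with particle spacing $n^{-1/2}$, and a layer along the wall with spacing $n^{-1}$. Each holds a positive fraction of the particles.

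\medskip For $\beta=2$, which is the case of random normal matrices, much is known under rotational symmetry. Seo \cite{Seo} computed the microscopic kernel. Theta functions were found in gap probabilities \cite{Ch} and in counting statistics \cite{ACCL}. Noda \cite{No} recently determined the fluctuations of radial linear statistics. Our starting point is the work of Ameur, Charlier and Cronvall \cite{ACC} on an annular wall. They show that the long-range correlations are given by a Szeg\H{o} kernel that oscillates with $n$, and they raise the problem of obtaining theta functions without rotational symmetry. For hard walls without symmetry, Cronvall and Wennman \cite{CW} have proved universality of the microscopic kernel, again at $\beta=2$.

\medskip Soft edges are better understood. At $\beta=2$, Gaussian fluctuations are proved in \cite{RV,AHM} and long-range correlations in \cite{AC}. Discrete Gaussian laws for certain disconnected droplets appear in \cite{ACCgap,ACheine}. For general $\beta$, the central limit theorem is due to Lebl\'e and Serfaty \cite{LS} and to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY}, see also \cite{Se}. These three works concern equilibrium measures with bounded density, and their hypotheses exclude test functions that detect the exchange of particles between components. For gases confined to a curve or a line we refer to \cite{Jo,JW}, and for the multi-cut case to \cite{Sh,BG}.

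\medskip Here we determine the macroscopic fluctuations in the pushed phase for all $\beta>0$ and all regular geometries. To our knowledge this is the first such result for $\beta\ne2$, and the first without rotational symmetry.

\medskip The method of \cite{LS,BBNY} moves the gas along a vector field. At a hard wall the field has to be tangential, so it cannot carry particles from the wall layer to the bulk. Nor can it carry them across a gap. Both exchanges contribute to the fluctuations at leading order, and both depend on the microscopic state of the gas, which is unknown for general $\beta$. We control them without describing that state, by transplanting a piece of one gas into another.

\section{Description of the model}

We write $d^2z$ for area, $|dz|$ for arclength and $\Delta=\partial_x^2+\partial_y^2$. Smooth means $C^\infty$. For signed measures, let
\[
U^\nu(z)=\int\log\frac1{|z-w|}\,d\nu(w),\qquad I(\nu,\nu')=\int U^\nu\,d\nu',\qquad I(\nu)=I(\nu,\nu).
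\]
Let the container $\Sigma\subset\C$ be a compact set with smooth boundary, not necessarily connected. Fix $Q\in C^\infty(\Sigma)$ and $\beta>0$. We study the probability measure on $\Sigma^n$ given by
\begin{equation}\label{gibbs}
d\PP_n\propto e^{-\frac\beta2H_n}\prod_{j=1}^nd^2z_j,\qquad H_n=\sum_{i\ne j}\log\frac1{|z_i-z_j|}+n\sum_{j=1}^nQ(z_j).
\end{equation}
The equilibrium measure $\mu$ minimizes $I(\nu)+\int Q\,d\nu$ among probability measures on $\Sigma$. Its support $S$ is the droplet. For a suitable constant, $\zeta=Q+2U^\mu-\mathrm{const}$ vanishes on $S$ and is nonnegative on $\Sigma$, see \cite{ST}. We assume the following.
\begin{enumerate}
\item[(A1)] $S$ is the disjoint union of the closures $S_1,\dots,S_p$ of smoothly bounded domains. Each component of $\partial S$ is either a component of $\partial\Sigma$ (a \emph{hard edge}) or lies in the interior of $\Sigma$ (a \emph{soft edge}). We denote by $W$ the union of the hard edges and by $\Gamma$ that of the soft edges.
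\item[(A2)] $d\mu=\rho\one_S\,d^2z+\sigma\one_W|dz|$, where $\rho=\Delta Q/4\pi$ is positive on $S$, and $\sigma$ is smooth and positive on $W$.
\item[(A3)] $\zeta>0$ on $\Sigma\setminus S$.
\end{enumerate}
For the basic example, take an ensemble that satisfies (A1)--(A3) with soft edges only, such as $Q=|z|^2$ in a large disc. Remove from $\Sigma$ any smoothly bounded open set whose closure lies in the interior of the droplet. The removed mass is swept to the boundary of this set, and $\sigma>0$ by Hopf's lemma, cf.\ \cite{CW}.

Let $\nn$ be the outer normal of $S$ and $d_S$ the distance to $S$. On $\Gamma$ we have $\zeta=0$ and $\nabla\zeta=0$, and outside $S$ we have $\Delta\zeta=\Delta Q$. Together with (A3) this gives
\begin{equation}\label{zeta}
\nabla\zeta=4\pi\rho\,d_S\,\nn+\bigO(d_S^2)\quad\text{near }\Gamma,\qquad \zeta\ge d_S^2/C\quad\text{on }\Sigma .
\end{equation}

\medskip The results are stated in terms of the electrostatics of the conductors $S_1,\dots,S_p$. Let $\M$ be the space of signed measures $\nu=\rho_\nu\one_S\,d^2z+\sigma_\nu\one_{\partial S}|dz|$ with $\rho_\nu\in C^\infty(S)$ and $\sigma_\nu\in C^\infty(\partial S)$. For real $f\in C^\infty(\Sigma)$, let $f^S$ be the bounded continuous function that equals $f$ on $S$ and is harmonic off $S$. We use two kinds of elements of $\M$.
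\begin{itemize}
\item For $q\in\R^p$ with $\sum q_i=0$, $\nu_q$ is the measure with $\nu_q(S_i)=q_i$ whose potential is constant on each $S_i$. It is carried by $\partial S$, and we denote its density by $\sigma_q$.
\item $\xi_f$ is the measure with $\xi_f(S_i)=0$ for all $i$ such that $f-U^{\xi_f}$ is constant on each $S_i$.
\end{itemize}
They are unique because $I$ is positive definite on measures of total mass zero. The $\nu_q$ are the measures $-\frac1{2\pi}\Delta f^S$ with $f$ locally constant on $S$. For general $f$,
\begin{equation}\label{split}
-\tfrac1{2\pi}\Delta f^S=\xi_f+\nu_x\qquad\text{for some }x\in\R^p\text{ with }\textstyle\sum x_i=0.
\end{equation}
Note that $I(\xi_f,\nu_q)=0$.

\medskip Fix neighbourhoods $V_i$ of the $S_i$ with disjoint closures. The observables are
\[
\mathbf q_i=\#\{j:z_j\in V_i\}-n\mu(S_i),\qquad \fl_nf=\sum_{j=1}^nf(z_j)-n\int f\,d\mu .
\]
The next section contains three theorems:
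\begin{enumerate}
\item Theorem \ref{thm:numbers} gives the law of $\mathbf q=(\mathbf q_1,\dots,\mathbf q_p)$,
\item Theorem \ref{thm:clt} gives the Laplace transform of $\fl_nf$,
\item Theorem \ref{thm:corr} gives the pair correlations at macroscopic distances.
\end{enumerate}

\section{Main results}

Put $\gamma=1-\frac\beta4$. Given a constant $\kappa$, define the \emph{chemical potential} $\varphi_n:S\to\R$ by
\begin{equation}\label{phi}
\varphi_n=\begin{cases}
\gamma\log(n\rho)&\text{in the interior of }S,\\
\gamma\log(n\rho)-\gamma&\text{on the soft edges }\Gamma,\\
2\gamma\log(n\sigma)+\kappa&\text{on the hard edges }W.
\end{cases}
\end{equation}
Let $\mathbb L_n$ be the set of $q\in\R^p$ such that $\sum q_i=0$ and $q_i+n\mu(S_i)\in\Z$ for all $i$. Define the theta series
\[
\Theta_n(f)=\sum_{q\in\mathbb L_n}\exp\Big(-\frac\beta2I(\nu_q)+\int(f-\varphi_n)\,d\nu_q\Big).
\]

\begin{theorem}\label{thm:numbers}\emph{(``Particle numbers'')}
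For each $\beta>0$ there are constants $\kappa=\kappa(\beta)\in\R$ and $c=c(\beta)>0$ such that the following holds for all $\Sigma,Q$ satisfying \emph{(A1)--(A3)}. As $n\to\infty$,
\begin{equation}\label{dg}
\PP_n(\mathbf q=q)=\frac1{\Theta_n(0)}\exp\Big(-\frac\beta2I(\nu_q)-\int\varphi_n\,d\nu_q\Big)\big(1+\bigO(n^{-c})\big),
\end{equation}
uniformly for $q\in\mathbb L_n$ with $|q|\le(\log n)^2$. These $q$ have total probability $1-\bigO(n^{-c})$.
\end{theorem}

Once the particle numbers are fixed, the remaining fluctuations are Gaussian.

\begin{theorem}\label{thm:clt}\emph{(``Linear statistics'')}
In the setting of Theorem \ref{thm:numbers}, let $f\in C^\infty(\Sigma)$ be real and put
\[
\mathsf e_n(f)=-\frac1\beta\int\varphi_n\,d\xi_f,\qquad \mathsf v(f)=\frac1\beta I(\xi_f).
\]
As $n\to\infty$,
\begin{align}
\log\E_n\big[e^{\fl_nf}\,\big|\,\mathbf q=q\big]&=\mathsf e_n(f)+\frac{\mathsf v(f)}2+\int f\,d\nu_q+\bigO(n^{-c}),\label{cond}\\
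\log\E_n\big[e^{\fl_nf}\big]&=\mathsf e_n(f)+\frac{\mathsf v(f)}2+\log\frac{\Theta_n(f)}{\Theta_n(0)}+\bigO(n^{-c}),\label{uncond}
\end{align}
uniformly for $q$ as in Theorem \ref{thm:numbers} and for $f$ in bounded subsets of $C^\infty(\Sigma)$.
\end{theorem}

\begin{remark}
If $S$ is connected, then $\fl_nf-\mathsf e_n(f)$ tends to a centred Gaussian variable of variance $\frac1{2\pi\beta}\int_\C|\nabla f^S|^2d^2z$. So the variance does not distinguish hard edges from soft ones. The mean does:
\[
\mathsf e_n(f)=-\Big(\frac1\beta-\frac14\Big)\,\xi_f(W)\log n+\mathrm{const}.
\]
In physical terms, there is a deterministic potential drop $\frac1\beta\big(\gamma\log(n\sigma^2/\rho)+\kappa\big)$ between the bulk and the wall. For $W=\emptyset$ and $p=1$ we recover the mean and variance found in \cite{LS}.
\end{remark}

\begin{remark}
The proof shows that $\kappa(\beta)$ exists and is universal, but does not evaluate it. For $\beta=2$ one example suffices. Let $\Sigma=\{|z|\le r\}$ with $r<1$, and $Q=f=|z|^2$. Then $\mathsf e_n(f)=r^2(\varphi_n(0)-\varphi_n(r))$, while the radial results of \cite{No} give the mean $\frac{r^2}2\log\frac{er^2}{2\pi n(1-r^2)^2}$. Hence $\kappa(2)=\frac12\log(8\pi^2/e)$.
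\end{remark}

We turn to pair correlations. Let $R_{n,k}$ be the correlation functions of \eqref{gibbs} with respect to area. Let $G(z,w)$ be the Dirichlet Green function of $\hat\C\setminus S$, with singularity $\log\frac1{|z-w|}$. It is zero when $z$ and $w$ lie in different components. Let $Y_n$ have the discrete Gaussian law on $\mathbb L_n$ that appears in \eqref{dg}. Let $Y$ be the continuous Gaussian vector on $\{\sum q_i=0\}$ with density proportional to $e^{-\frac\beta2I(\nu_q)}$. For distinct $z,w\in\partial S$ define
\[
\mathcal C_n(z,w)=-\frac1{4\pi^2\beta}\,\partial_{\nn_z}\partial_{\nn_w}G(z,w)+\Cov\big(\sigma_{Y_n}(z),\sigma_{Y_n}(w)\big)-\Cov\big(\sigma_Y(z),\sigma_Y(w)\big).
\]

\begin{theorem}\label{thm:corr}\emph{(``Long-range correlations'')}
In the setting of Theorem \ref{thm:numbers}, let $f_1,f_2\in C^\infty(\Sigma)$ have disjoint supports. As $n\to\infty$,
\begin{multline*}
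\iint f_1(z)f_2(w)\big(R_{n,2}(z,w)-R_{n,1}(z)R_{n,1}(w)\big)\,d^2z\,d^2w\\
=\iint_{\partial S\times\partial S}f_1(z)f_2(w)\,\mathcal C_n(z,w)\,|dz||dw|+o(1).
\end{multline*}
\end{theorem}

The first term of $\mathcal C_n$ is the electrostatic prediction, and it is asymptotic to \eqref{janco} as $w\to z$. The other two vanish when $S$ is connected. For a ring-shaped wall everything can be written out. Recall the Jacobi function $\theta(x;\tau)=\sum_{j\in\Z}e^{\pi ij^2\tau+2\pi ijx}$.

\begin{corollary}\label{cor:ring}\emph{(``Annular wall'')}
Suppose that $p=2$, that $S_1\subset\{|z|\le r_1\}$ and $S_2\subset\{|z|\ge r_2\}$ with $r_1<r_2$, and that both circles $|z|=r_j$ are hard edges. Let $\langle\cdot\rangle_j$ denote the mean over $|z|=r_j$, and put
\[
\ell=\log\frac{r_2}{r_1},\qquad x_n=n\mu(S_1)+\frac{4-\beta}{2\beta\ell}\big(\langle\log\sigma\rangle_2-\langle\log\sigma\rangle_1\big),\qquad \mathcal F_n=\frac{(\log\theta)''\big(x_n;\frac{2\pi i}{\beta\ell}\big)}{(2\pi\beta\ell)^2}.
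\]
For $z,w$ on these circles and $t=\arg(z/w)$,
\[
|zw|\,\mathcal C_n(z,w)=\begin{cases}
-\dfrac1{8\beta\ell^2}\displaystyle\sum_{j\in\Z}\sinh^{-2}\frac{\pi(t+2\pi j)}{2\ell}+\mathcal F_n,&|z|=|w|,\\[4mm]
-\dfrac1{8\beta\ell^2}\displaystyle\sum_{j\in\Z}\cosh^{-2}\frac{\pi(t+2\pi j)}{2\ell}-\mathcal F_n,&|z|\ne|w|.
\end{cases}
\]
\end{corollary}

\begin{remark}
For $\beta=2$ and $Q=|z|^2$, this theta function has the same modulus, and the same argument modulo $1$, as the one in \cite[Theorem 3.1]{ACC}. The asymptotics in \cite{ACC} are pointwise, while ours are tested against smooth functions, and we say nothing about microscopic limits. Assumptions (A1)--(A3) also exclude corners, walls that meet a soft edge, and the singularities at the origin that are allowed in \cite{ACC}.
\end{remark}

\textbf{Outline of the paper.} In Section \ref{sec:pot} we pass to a grand canonical ensemble and bound its potential by a power of $\log n$, up to and across the walls. The argument is close to the use of weighted Lagrange polynomials by Ameur and Romero \cite{A,AR}. The sharp size of the maximum in the bulk is known from \cite{LLZ}.

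In Section \ref{sec:glue} we estimate the cost of cutting a configuration into pieces and reassembling them. We use smeared charges and the electric field as in \cite{AS,Se}, and a random move followed by Jensen's inequality as in Thoma's work \cite{Th}. A first application is that the gas carries no shear stress. This quantity is the anisotropy of \cite{LS} and the angle term of \cite{BBNY}, where it is controlled through expansions of the free energy.

In Section \ref{sec:ward} we adapt the method of Ward identities \cite{Jo,AHM,LS,BBNY} to a wall, using vector fields that are conformal on it. Section \ref{sec:exch} treats the exchanges of particles that no vector field can perform. Theorems \ref{thm:numbers} and \ref{thm:clt} are proved in Section \ref{sec:main}, and Theorem \ref{thm:corr} and its corollary in Section \ref{sec:corr}. Apart from classical potential theory and elliptic regularity, the proofs are self-contained.

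\section{Bounds on the electrostatic potential}\label{sec:pot}

A dilation of the plane adds a constant to $\varphi_n$. This does not affect the theorems, since $\varphi_n$ is only integrated against measures of total mass zero. We may therefore assume that $\Sigma\subset D(0,\frac14)$. Recall that $I$ is positive definite on distributions of finite energy supported in $D(0,\frac12)$.

Constants $C$ may depend on $\beta,\Sigma,Q$ and on the constants in the hypotheses. The exponents $c,c_0,c_1,\dots$ depend at most on $\beta$. We write $A\lesssim B$ if $A\le(\log n)^CB$ for large $n$, and $A=\tO(B)$ if $|A|\lesssim B$. A quantity is \emph{negligible} if it is $\bigO(n^{-j})$ for every $j$. Negligible terms are omitted from error bounds. The total variation of $\nu$ is $\|\nu\|$. The signed distance to $W$, positive in $\Sigma$, is $d_W$.

A \emph{background} is a measure $b=\rho_b\one_S\,d^2z+\sigma_b\one_W|dz|$ with $n/C\le\rho_b,\sigma_b\le Cn$. A \emph{tilt} is a real $f\in C^\infty(\Sigma)$ with $\|f\|_{C^3}\lesssim1$. We extend it to $\C$ with the same bound. A configuration $X$ of $N\ge0$ points in $\Sigma$ is identified with its counting measure, and $\int dX$ stands for $\sum_N\frac1{N!}\int_{\Sigma^N}$. Put
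\begin{align*}
E(X-b)&=\sum_{z,w\in X,\ z\ne w}\log\frac1{|z-w|}-2\int U^b\,dX+I(b),\\
\W_{b,f}(X)&=\exp\Big(-\frac\beta2E(X-b)-\frac{\beta n}2\int\zeta\,dX+\int f\,d(X-b)\Big),\qquad Z(b,f)=\int\W_{b,f}\,dX .
\end{align*}
The corresponding probability measure is $\PP_{b,f}$. We drop $f$ when it is zero. If $b=n\mu$ and $N=n$, the exponent equals $-\frac\beta2H_n+\fl_nf$ plus a constant. So $\PP_n$ is $\PP_{n\mu}$ conditioned on $N=n$.

Adding a point $z$ to $X$ multiplies the weight by
\[
\Lambda(z,X)=\exp\big(-\beta U^{X-b}(z)-\tfrac{\beta n}2\zeta(z)+f(z)\big).
\]
This gives the Georgii--Nguyen--Zessin identity \cite{NZ}: for $u\ge0$,
\begin{equation}\label{gnz}
\E_{b,f}\sum_{z\in X}u(z,X-\delta_z)=\E_{b,f}\int_\Sigma u(z,X)\Lambda(z,X)\,d^2z .
\end{equation}

Let $T=(\log n)^3$ and $\eta=e^{-4T}$. Let $X_\eta$ be obtained by spreading each point of $X$ uniformly over the disc of radius $\eta$ around it. Throughout the paper,
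\[
m=X_\eta-b,\qquad h=U^m,\qquad\text{so that }-\Delta h=2\pi m .
\]
Let $\G$ be the event that
\begin{enumerate}
\item[(i)] $N\le Cn$,
\item[(ii)] $\sup_\Sigma\Lambda(\cdot,X)\le e^T$,
\item[(iii)] $\Lambda(z,X-\delta_z)\ge e^{-T}$ for all $z\in X$,
\item[(iv)] the points of $X$ are at distance at least $e^{-2T}$ from each other and from $\partial\Sigma$.
\end{enumerate}

\begin{lemma}\label{lem:pot}
For every background and tilt, $\E_{b,f}N^j=\bigO(n^j)$ for each $j$, and $\PP_{b,f}(\G^c)\le n^Ce^{-T}$. On $\G$ we have $|h|\lesssim1$ in $D(0,\frac12)$, and $d_S(z)\lesssim n^{-1/2}$ for all $z\in X$.
\end{lemma}

\begin{proof}
The interaction is at least $\log2$ on $\Sigma\times\Sigma$, and $U^b\le Cn$. Hence $\W(X)\le\W(\emptyset)e^{-N(N-1)/C+CnN}$. This bounds the moments of $N$ and shows that (i) fails with probability $\bigO(e^{-n})$.

Write $\Lambda(\cdot,X)=|P|^\beta e^\psi$, where $P$ is the monic polynomial with zeros $X$. The potential $U^b$ has modulus of continuity $Cnr\log\frac1r$, so $\psi$ varies by $\bigO(1)$ on discs of radius $n^{-2}$. Let $z_0$ maximize $\Lambda$, and take a closed disc $D\subset\Sigma$ of radius $n^{-2}$ that contains $z_0$. Then $|P|\le C|P(z_0)|$ on $D$. Since $\deg P=N$, such a bound persists when the radius is multiplied by $1+\frac1{N+1}$. By Cauchy's estimate, $|P|\ge\frac12|P(z_0)|$ within distance $1/(Cn^2(N+1))$ of $z_0$. Thus $\sup\Lambda\le Cn^4(N+1)^2\int_\Sigma\Lambda$, and \eqref{gnz} gives
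\[
\E\big[(N+1)\sup\Lambda\big]\le Cn^4\,\E N^4\le Cn^8 .
\]
This takes care of (ii). It also takes care of (iv), because by \eqref{gnz} the expected number of offending points is at most $Ce^{-2T}\E[(N+1)\sup\Lambda]$. For (iii), apply \eqref{gnz} to $u=1/\Lambda$.

Now let $X\in\G$. Outside the small discs, $h=U^{X-b}$. On the closed disc around $z\in X$, (i) and (iv) give
\begin{equation}\label{ondisc}
h=U^{X-\delta_z-b}(z)+4T+\bigO(1).
\end{equation}
So there is $M\lesssim1$ such that $h\le M$ on the discs, by (iii), and $h\ge-M$ on $S$, by (ii). The function $h$ is subharmonic off the discs and superharmonic off $S$. With $a=m(\C)$, it equals $-a\log|z|+o(1)$ at infinity, and its mean on $|z|=\frac12$ is $a\log2$.

Suppose that $a\ge0$. The maximum principle gives $h\le M$ on $\C$. Then $M-h$ is nonnegative and harmonic in $|z|>\frac14$, with mean at most $M$ on $|z|=\frac12$. By Harnack's inequality, $h\ge-CM$ on that circle. The minimum principle in $D(0,\frac12)\setminus S$ extends this bound to $D(0,\frac12)$. If $a<0$, argue in the same way with $-h$, exchanging the roles of $S$ and the discs.

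Finally, \eqref{ondisc}, (iii) and the bound on $h$ give $n\zeta(z)\lesssim1$ for $z\in X$. Now use \eqref{zeta}.
\end{proof}

If a random variable is bounded by a polynomial in $n$ and $N$, then by Cauchy--Schwarz $\G^c$ contributes negligibly to its expectation. We use this without further comment.

\begin{lemma}\label{lem:local}
The following estimates hold on $\G$.
\begin{enumerate}
\item[(a)] If $\psi\in C^2_c(D(0,\frac12))$ and $|\nabla\psi|\le n^C$, then $\int\psi\,d(X-b)=\tO(\|\Delta\psi\|_{L^1})$.
\item[(b)] If $D$ is a disc of radius at least $n^{-2}$ with $4D\subset D(0,\frac12)$, then
\[
X_\eta(2D)+\int_D|\nabla h|^2\lesssim1+b(4D).
\]
\item[(c)] If $\frac1n\le\ell\le s\le1$ and $\ell$ is small, then for every $z$,
\[
\int_{D(z,s)\cap\{|d_W|\le\ell\}}|d_W|\,|\nabla h|^2\lesssim s(1+n\ell^2).
\]
\item[(d)] If $\nu$ has an area density on $S$ and an arclength density on $W$, both bounded by $n^C$, then $\int U^\nu d(X-b)=\tO(\|\nu\|)$.
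\end{enumerate}
Moreover, any two backgrounds satisfy
\begin{equation}\label{lip}
\log Z(b',f)-\log Z(b,f)=\tO(\|b'-b\|).
\end{equation}
\end{lemma}

\begin{proof}
In (a) and (d), replacing $X$ by $X_\eta$ is negligible. We then use $\int\psi\,dm=-\frac1{2\pi}\int h\Delta\psi$ and $\int U^\nu dm=\int h\,d\nu$. For (b), apply the first of these identities to a cutoff function, and then use
\[
\int\psi|\nabla h|^2=\frac12\int h^2\Delta\psi+2\pi\int\psi h\,dm .
\]
For (c), let $r$ be dyadic between $\frac1n$ and $\ell$. The part where $r\le|d_W|\le2r$ is covered by $\bigO(s/r)$ discs $D$ of radius $r/8$ with $4D\cap W=\emptyset$. By (b), each has energy $\tO(1+nr^2)$. The part where $|d_W|\le\frac2n$ is covered by $\bigO(ns)$ discs of radius $\frac1n$, each with energy $\tO(1)$. Summing gives (c). Finally,
\begin{equation}\label{deriv}
\frac d{dt}\log Z(b+t\nu,f)=\beta\,\E_{b+t\nu,f}\int U^\nu\,d(X-b-t\nu)-\int f\,d\nu ,
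\end{equation}
so \eqref{lip} follows from (d) with $\nu=b'-b$.
\end{proof}

\section{Rearrangements and the shear stress}\label{sec:glue}

\subsection{The cost of a rearrangement}

We consider either one system, or two independent systems on separate copies of $\C$, which we call sheets. The two systems may have different $\Sigma$ and $Q$, and values of $n$ within a factor $2$ of each other. When there are two sheets we take $f=0$. Charges on different sheets do not interact, so energies add and partition functions multiply. The event $\G$ is imposed on both sheets. On each sheet we fix a small disc $B$ with $B\cap\Sigma\subset S$. The union of these discs is also called $B$.

\begin{definition}
A \emph{rearrangement} consists of a bounded number of smooth weights $\chi_a\ge0$ and orientation preserving diffeomorphisms $\Phi_a$, defined near $\supp\chi_a$, with the following properties.
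\begin{enumerate}
\item[(R1)] $\sum\chi_a=1$ and $\sum\tilde\chi_a=1$, where $\tilde\chi_a=\chi_a\circ\Phi_a^{-1}$.
\item[(R2)] One of the maps is the identity. For the others, $\chi_a$ and $\tilde\chi_a$ are supported in $B$, and $\Phi_a(z)\in\Sigma$ if and only if $z\in\Sigma$. The first and second derivatives of $\Phi_a^{\pm1}$ are $\bigO(1)$, and $|\db\Phi_a|\le\varepsilon$.
\item[(R3)] The \emph{seam} $F$, the closure of the set where some $\chi_a$ lies in $(0,1)$, is covered by $J\ge1$ small discs $D_j$ of radius $w\ge n^{-2}$. Moreover $|\nabla^i\chi_a|\le Cw^{-i}$ for $i=1,2$.
\end{enumerate}
The rearranged background is $b'=\sum_a(\Phi_a)_*(\chi_ab)$, and the \emph{cost} is
\[
\mathfrak c=J^2+\sum_jb(4D_j)+(\varepsilon^2+\osc_Bf)\big(1+b(4B)\big).
\]
\end{definition}

By (R1) and (R2), $b'$ is again a background.

\begin{lemma}\label{lem:glue}
For any rearrangement, let
\[
R=2\gamma\sum_a\int\chi_a\log|\partial\Phi_a|\,dX-\frac{2\beta}\pi\sum_a\re\int\chi_a\frac{\db\Phi_a}{\partial\Phi_a}(\partial h)^2\,d^2z .
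\]
Then $\log\E_{b,f}[\one_\G\,e^R]\le\log Z(b',f)-\log Z(b,f)+\tO(\mathfrak c)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a random move.} Independently for each $z\in X$, choose $z'$ uniformly in $D(z,\eta)$, choose $a$ with probability $\chi_a(z')$, and move $z$ to $\Phi_a(z')$. Call the result $X'$, and write $\mathbf E$ for the expectation over these choices. For one point and any $u\ge0$, (R1) gives
\[
\int\mathbf E\big[u(\Phi_a(z'))\det D\Phi_a(z')\big]d^2z=\int u\sum_a\tilde\chi_a=\int u .
\]
Apply this in each variable to $\W_{b',f}$, extended by zero outside $\Sigma$. Restricting to $\G$ and using Jensen's inequality, we get
\begin{equation}\label{jensen}
Z(b',f)\ge\int_\G\exp\Big(\mathbf E\log\W_{b',f}(X')+\sum_{z\in X}\mathbf E\log\det D\Phi_a(z')\Big)\,dX .
\end{equation}
Fix $X\in\G$. By (iv) and (R2), $X'$ lies in $\Sigma$. Let $\pi_z$ be the law of the image of $z$, and let $I_\eta$ be the energy of one smeared point. Put
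\[
m'=\sum_{z\in X}\pi_z-b'=\sum_a(\Phi_a)_*(\chi_am).
\]
By independence, $\mathbf E\,E(X'-b')=I(m')-\sum_zI(\pi_z)$. Since the small discs are disjoint, $E(X-b)=I(m)-\sum_zI_\eta$ up to a negligible term.

If $D(z,\eta)$ misses $F$, only one map $\Phi_a$ acts on it. Then, up to a negligible term,
\[
I(\pi_z)=I_\eta-\log|\partial\Phi_a(z)| .
\]
Indeed, the difference of two independent uniform points of a disc has a rotation invariant law, and the mean of $\log|\partial\Phi_a\,e^{it}+\db\Phi_a\,e^{-it}|$ over $t$ is $\log|\partial\Phi_a|$. By Lemma \ref{lem:local}(b) there are $\tO(\mathfrak c)$ other points, and for each of them $I(\pi_z)$ and $I_\eta$ are $\tO(1)$.

Next, $\log\det D\Phi_a=2\log|\partial\Phi_a|+\bigO(\varepsilon^2)$. The term with $\zeta$ changes negligibly because $B\cap\Sigma\subset S$. The tilt changes by $\int f\,d(m'-m)=\tO(\mathfrak c)$. So the exponent in \eqref{jensen} equals
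\begin{equation}\label{expo}
\log\W_{b,f}(X)+2\gamma\sum_a\int\chi_a\log|\partial\Phi_a|\,dX-\frac\beta2\big(I(m')-I(m)\big)+\tO(\mathfrak c).
\end{equation}

\emph{Step 2: the field energy.} Put $h_a=h\circ\Phi_a^{-1}$ and $h'=\sum\tilde\chi_ah_a$. Then $h'=h$ off $B$. Let
\[
A_a=\frac{D\Phi_a\,D\Phi_a^{\mathsf T}}{\det D\Phi_a}\circ\Phi_a^{-1}=\mathrm{Id}+\bigO(\varepsilon).
\]
A change of variables shows that $(\Phi_a)_*\Delta h=\dv(A_a\nabla h_a)$. Therefore
\[
-2\pi m'=\sum_a\tilde\chi_a\dv(A_a\nabla h_a)=\Delta h'+\dv V+e,
\]
where
\[
V=\sum_a\big(\tilde\chi_aA_a\nabla h_a-h_aA_a\nabla\tilde\chi_a\big)-\nabla h',\qquad e=\sum_ah_a\dv(A_a\nabla\tilde\chi_a).
\]
Let $P_a=(B\cap\supp\chi_a)\setminus F$ and $\tilde F=\bigcup_a\Phi_a(F\cap\supp\chi_a)$. By (R1), $B$ is partitioned by $F$ and the $P_a$, and also by $\tilde F$ and the $\Phi_a(P_a)$. On $\Phi_a(P_a)$ we have $h'=h_a$, $V=(A_a-\mathrm{Id})\nabla h_a$ and $e=0$. Both $V$ and $e$ vanish off $B$. By Lemmas \ref{lem:pot} and \ref{lem:local}(b),
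\[
\int_F|\nabla h|^2+\int_{\tilde F}|\nabla h'|^2+\int|V|^2\lesssim\mathfrak c,\qquad\|e\|_{L^1}\lesssim J,\qquad\|e\|_{L^\infty}\lesssim w^{-2}.
\]
Hence $I(\dv V+e)\le4\pi\int|V|^2+2I(e)\lesssim\mathfrak c$, and $\int h'e=\tO(\mathfrak c)$. Since $h'$ is the potential of $-\frac1{2\pi}\Delta h'$, expanding the quadratic form gives
\[
2\pi\big(I(m')-I(m)\big)=\int_B\big(|\nabla h'|^2+2\nabla h'\cdot V-|\nabla h|^2\big)+\tO(\mathfrak c).
\]
The integral of $|\nabla h'|^2+2\nabla h'\cdot V$ over $\tilde F$ is $\tO(\mathfrak c)$. Over $\Phi_a(P_a)$ it equals
\[
\int_{P_a}\Big(2|\nabla h|^2-\det D\Phi_a\,|(\nabla h_a)\circ\Phi_a|^2\Big).
\]
By the chain rule, $(\partial h_a)\circ\Phi_a=\big(\overline{\partial\Phi_a}\,\partial h-\overline{\db\Phi_a}\,\db h\big)/\det D\Phi_a$. So the last integrand is
\[
|\nabla h|^2+8\re\Big(\frac{\db\Phi_a}{\partial\Phi_a}(\partial h)^2\Big)+\bigO(\varepsilon^2)|\nabla h|^2 .
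\]
We conclude that
\[
I(m')-I(m)=\frac4\pi\sum_a\re\int\chi_a\frac{\db\Phi_a}{\partial\Phi_a}(\partial h)^2+\tO(\mathfrak c).
\]
Inserting this in \eqref{expo} and \eqref{jensen} proves the lemma.
\end{proof}

\subsection{Vanishing of the shear stress}

The function $(\partial h)^2$ represents the Maxwell stress tensor. Lemma \ref{lem:local}(b) bounds its integral over a bulk disc of radius $s\ge n^{-1/2}$ by $\tO(ns^2)$. The next result gains a power. The reason is that a cell under stress could lower its energy by slipping. Put $c_0=\frac1{36}$.

\begin{proposition}\label{prop:stress}
Let $D$ be a disc of radius $s\ge n^{-1/2}$ such that $4D$ lies in the interior of $S$. Suppose that $|\nabla\rho_b|\le Cn/s$ on $4D$. If $\psi$ is supported in $D$, with $|\psi|\le C$ and $|\nabla\psi|\le C/s$, then
\[
\E_{b,f}\Big[\one_\G\Big|\int\psi\,(\partial h)^2\Big|\Big]\lesssim(ns^2)^{1-c_0}.
\]
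\end{proposition}

\begin{proof}
Let $L=(ns^2)^{1/6}$. By Lemma \ref{lem:local}(b) we may assume that $L$ is large. Put
\[
\ell=Ln^{-1/2},\qquad w=L^{2/3}n^{-1/2},\qquad t=\pm L^{-1/6}.
\]
Let $u$ be the indicator of $[0,\ell]$ mollified at scale $w$, so that $\sum_{j\in\Z}u(x+j\ell)=1$. Use Cartesian coordinates $x+iy$ with origin in $2D$, and let $\chi=u(x)u(y)$.

We shear the cell as if it were a cylinder. Besides the identity, with weight $1-\chi$, take
\[
\Phi_j(x+iy)=x+ty+j\ell+iy,\qquad\chi_j=u(x)\,u(y)\,u(x+ty+j\ell),\qquad j=-1,0,1 .
\]
Both the $\chi_j$ and the $\tilde\chi_j$ sum to $\chi$. This is a rearrangement with $J=\bigO(L^{1/3})$ and $\varepsilon=|t|/2$. Also $\osc_Bf\lesssim\ell\le L^{-2}$. Its cost is therefore $\tO(L^{5/3})$.

The maps preserve area, so $\|b'-b\|\le C(n\ell/s)\ell^2=C$. Since $\partial\Phi_j=1-\frac{it}2$ and $\db\Phi_j=\frac{it}2$, on $\G$ we have
\[
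R=\frac{\beta t}\pi\im\int\chi\,(\partial h)^2+\tO(L^{5/3}).
\]
By Lemma \ref{lem:glue} and \eqref{lip}, $\log\E[\one_\G e^R]\lesssim L^{5/3}$. Apply Markov's inequality for both signs of $t$. Outside an event of negligible probability,
\[
\Big|\im\int\chi\,(\partial h)^2\Big|\lesssim L^{2-1/6}.
\]
By linearity we may take $\psi$ real. The translates of $\chi$ by $\ell\Z^2$ form a partition of unity, and $\bigO(L^4)$ of them meet $D$. On each of them $\psi$ is constant up to $\bigO(\ell/s)=\bigO(L^{-2})$. Summing, we get $\im\int\psi(\partial h)^2=\tO(L^{6-1/6})$ outside an event of negligible probability. Rotating the grid by $\pi/4$ gives the same bound for the real part. On the exceptional event use Lemma \ref{lem:local}(b).
\end{proof}

\section{Ward's identity at a hard wall}\label{sec:ward}

For a background $b$, define
\[
\Ent(b)=\gamma\int_S\rho_b(\log\rho_b-1)\,d^2z+2\gamma\int_W\sigma_b(\log\sigma_b-1)\,|dz|,\qquad\Psi(b)=\log Z(b)+\Ent(b).
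\]
In this section the densities of $b$ are smooth. Let $\varphi_b$ equal $\gamma\log\rho_b$ in the interior of $S$, $\gamma\log\rho_b-\gamma$ on $\Gamma$, and $2\gamma\log\sigma_b$ on $W$. Thus $\varphi_n=\varphi_{n\mu}+\kappa\one_W$. We shall see that $\Psi$ hardly changes when mass is moved inside one component of the bulk, or along one hard edge.

Let $v$ be a smooth vector field, viewed as a complex function. Assume that it is supported in $D(0,\frac13)$, is tangent to $W$, and vanishes near $\partial\Sigma\setminus W$. On $W$ write $v=v_\tau\tau$, where $\tau$ is the unit tangent, and denote arclength derivatives by a prime. Define
\[
\nu[v]=-\dv(vb)=-\dv(\rho_bv)\one_S\,d^2z+\rho_b\,v\cdot\nn\,\one_\Gamma|dz|-(\sigma_bv_\tau)'\one_W|dz| .
\]

\begin{lemma}\label{lem:ward}
Suppose in addition that $\db v=0$ on $W$ and that $\|v\|_{C^3}\le n^C$. Then
\begin{multline*}
\E_{b,f}\Big[\beta\int U^{\nu[v]}d(X-b)+\frac{\beta n}2\int v\cdot\nabla\zeta\,dX\Big]\\
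=\int(f-\varphi_b)\,d\nu[v]+\tO\Big(\|v\|_{W^{3,1}}+\E_{b,f}\Big[\one_\G\Big|\int\db v\,(\partial h)^2\Big|\Big]\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $K(z,w)=\re\frac{v(z)-v(w)}{z-w}$, which is bounded. Off $W$ we have $U^{\nu[v]}(z)=\int\re\frac{v(w)}{z-w}\,db(w)$, and so
\[
v\cdot\nabla U^b=-\int K(\cdot,w)\,db(w)-U^{\nu[v]} .
\]
Regularizing the logarithm and symmetrizing, we also get $\int U^{\nu[v]}db=-\frac12\iint K\,db\,db$.

Since $v$ is tangent to $\partial\Sigma$, the integral of $\sum_j\dv_{z_j}(v(z_j)\W_{b,f})$ over $\Sigma^N$ vanishes. By the two identities above, this says that the left side in the lemma equals
\[
\E_{b,f}\Big[\int(\dv v+v\cdot\nabla f)\,dX+\frac\beta2\iint_{z\ne w}K\,d(X-b)\,d(X-b)\Big].
\]
On $\G$, smearing the points changes the off-diagonal terms negligibly, by (iv) and the bound $|\nabla K|\le n^C/|z-w|$. Up to a negligible error, it adds the diagonal term $\re\partial v(z)=\frac12\dv v(z)$ for each $z\in X$. The formula $v(z)=\frac1\pi\int\frac{\db v(y)}{z-y}\,d^2y$ gives
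\[
\iint K\,dm\,dm=-\frac4\pi\re\int\db v\,(\partial h)^2 .
\]
The left side in the lemma is therefore, up to a negligible term,
\[
\E_{b,f}\Big[\one_\G\Big(\int(\gamma\dv v+v\cdot\nabla f)\,dX-\frac{2\beta}\pi\re\int\db v\,(\partial h)^2\Big)\Big].
\]
By Lemma \ref{lem:local}(a) we can replace $dX$ by $db$, with an error $\tO(\|v\|_{W^{3,1}})$. By definition, $\int v\cdot\nabla f\,db=\int f\,d\nu[v]$. Since $\db v=0$ on $W$, we have $\dv v=2v_\tau'$ there. Integration by parts then gives
\[
\int\varphi_b\,d\nu[v]=\gamma\int_Sv\cdot\nabla\rho_b-\gamma\int_\Gamma\rho_b\,v\cdot\nn+2\gamma\int_W\sigma_b'v_\tau=-\gamma\int\dv v\,db.\qedhere
\]
\end{proof}

Any tangential field can be made conformal on $W$. Fix a smooth $\vartheta$ supported in $[-1,1]$ and equal to $1$ near $0$. Since $|\db d_W|=\frac12$ near $W$, for small $\ell$ we may define
\begin{equation}\label{correct}
v^{\ell}=v-\vartheta(d_W/\ell)\,d_W\,\frac{\db v}{\db d_W}.
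\end{equation}
On $W$ this field satisfies $v^\ell=v$ and $\db v^\ell=0$.

\subsection{Transport at the macroscopic scale}

For $\nu\in\M$ let $\|\nu\|_6=\|\rho_\nu\|_{C^6(S)}+\|\sigma_\nu\|_{C^6(\partial S)}$. Call $b$ \emph{regular} if $\|b-n\mu\|_6\le C\sqrt n$. Call $\nu$ \emph{balanced} if it gives mass zero to every $S_i$ and to every component $W_j$ of $W$. Put $c_1=c_0/2$.

\begin{proposition}\label{prop:macro}
Let $b$ be regular and let $\nu\in\M$ be balanced.
\begin{enumerate}
\item[(a)] If $u\in C^\infty(\Sigma)$ and $u=\beta U^\nu$ on $S$, then for every tilt $f$,
\[
\E_{b,f}\int u\,d(X-b)=\int(f-\varphi_b)\,d\nu+\tO\big(n^{-c_1}(\|\nu\|_6+\|u\|_{C^2})\big).
\]
\item[(b)] If $b+\nu$ is a regular background, then $\Psi(b+\nu)-\Psi(b)=\tO(n^{-c_1}\|\nu\|_6)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (a) we may assume that $\|\nu\|_6+\|u\|_{C^2}\le1$.

\emph{The vector field.} As $\nu(W_j)=0$, we can solve $(\sigma_bv_\tau)'=-\sigma_\nu$ on $W$. Prescribe $v=v_\tau\tau$ on $W$ and $v=\sigma_\nu\nn/\rho_b$ on $\Gamma$. As $\nu(S_i)=0$, the equation $\dv(\rho_bv)=-\rho_\nu$ has a solution in $S$ with these boundary values. Indeed, take $\rho_bv=\nabla\psi_1+\nabla^\perp\psi_2$. Here $\psi_1$ solves a Neumann problem, and $\psi_2$ vanishes on $\partial S$ and has the normal derivative needed to correct the tangential component. Schauder estimates give $\|v\|_{C^4}\le C/n$. Extend $v$, with the same bound, so that it is supported in a small neighbourhood of $S$. Then $\nu[v]=\nu$.

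Apply Lemma \ref{lem:ward} to $v^\ell$ with $\ell=n^{-1/4}$. The field $v^\ell-v$ is supported in $|d_W|\le\ell$ and has $C^1$ norm $\bigO(1/n)$. So $\nu[v^\ell]-\nu$ has a bounded area density, supported in that strip. By Lemma \ref{lem:local}(d), replacing $\nu[v^\ell]$ by $\nu$ costs $\tO(\ell)$. Also $\|v^\ell\|_{W^{3,1}}\le C/(n\ell)$.

\emph{The stress term.} Split $\int\db v^\ell(\partial h)^2$ by a partition of unity at scale $\ell$. The pieces are of four kinds.
\begin{itemize}
\item Within distance $C\ell$ of $W$ we have $|\db v^\ell|\le C|d_W|/(n\ell)$. These pieces contribute $\tO(\ell)$ by Lemma \ref{lem:local}(c).
\item The pieces within distance $C\ell$ of $\Gamma$ contribute $\tO(\ell)$ by Lemma \ref{lem:local}(b).
\item The other pieces outside $S$ contribute $\tO(1/(n\ell^2))$, also by Lemma \ref{lem:local}(b).
\item The other pieces inside $S$ contribute $\tO((n\ell^2)^{-c_0})=\tO(n^{-c_1})$ by Proposition \ref{prop:stress}.
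\end{itemize}

\emph{The soft edges.} It remains to compare $\frac{\beta n}2v\cdot\nabla\zeta$ with $u-\beta U^\nu$. Both vanish on $S$. The potential $U^\nu$ is smooth up to $\Gamma$ from either side, and its normal derivative jumps by $-2\pi\sigma_\nu$. So outside $S$ and near $\Gamma$, using also \eqref{zeta},
\[
u-\beta U^\nu=2\pi\beta\sigma_\nu d_S+\bigO(d_S^2),\qquad\frac{\beta n}2v\cdot\nabla\zeta=2\pi\beta\sigma_\nu\frac{n\rho}{\rho_b}\,d_S+\bigO(d_S^2).
\]
On $\G$ the two differ by $\tO(1/n)$ at each point of $X\setminus S$, by Lemma \ref{lem:pot} and the regularity of $b$. There are $\tO(\sqrt n)$ such points, by Lemma \ref{lem:local}(b). This proves (a).

In (b), $\sigma_\nu$ vanishes on $\Gamma$. The same proof then applies to $u=\beta U^\nu$, and $\|u\|_{C^2}$ is not needed. By \eqref{deriv} and the identity $\frac d{dt}\Ent(b+t\nu)=\int\varphi_{b+t\nu}\,d\nu$, we get $\frac d{dt}\Psi(b+t\nu)=\tO(n^{-c_1}\|\nu\|_6)$ for $0\le t\le1$.
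\end{proof}

\subsection{Transport to small scales}

For each $i$, fix a probability measure $\omega_i$ with a smooth density, compactly supported in the interior of $S_i$. For each $j$, let $\varpi_j$ be normalized arclength on $W_j$. We call these the \emph{reference measures}, of dimension $d=2$ and $d=1$ respectively.

Let $\omega$ be a reference measure of dimension $d$ and let $z\in\supp\omega$. Let $g$ be a smooth probability density on $\R^d$, supported in $|x|\le2$, with $|\nabla^jg|\le CK^j$ for $0\le j\le6$. Define the bump $g_{z,s}=s^{-d}g(x/s)\,dx$. Here $x$ is the displacement from $z$ if $d=2$, and arclength along $W$ from $z$ if $d=1$. We use the same symbol for the density of the bump. Put $a_0=c_1/12$.

\begin{proposition}\label{prop:shrink}
Let $b$ be regular and fix $a>0$. Suppose that $n^a\le L\le n^{a_0}$, $1\le K\le\sqrt L$, $s_0\asymp Ln^{-1/d}$ and $k=o(L^d)$. Then
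\[
\Psi(b+kg_{z,s_0})=\Psi(b+k\omega)+\tO\big(|k|K^4L^{-2c_0}\big).
\]
For $d=2$ the same holds with $g_{z,s_0}$ replaced by $\frac12(g_{z,s_0}+g_{z',s_0})$, uniformly for $z,z'\in\supp\omega$.
\end{proposition}

\begin{proof}
For $s_0\le s\le1/L$ let $b_s=b+kg_{z,s}$. This is a background, and the $j$th derivatives of its densities are $\bigO(n(K/s)^j)$. Since $\|g_{z,1/L}\|_6\le CL^{11}$, Proposition \ref{prop:macro}(b) gives $\Psi(b_{1/L})=\Psi(b+k\omega)+\tO(|k|/L)$. So it suffices to bound $s\,\partial_s\Psi(b_s)$. Note that $s\,\partial_sb_s=-k\dv_x(xg_{z,s})$.

If $d=2$, take $v=kxg_{z,s}/\rho_{b_s}$. Relative to $b_s$ we have $\nu[v]=s\,\partial_sb_s$, and $v\cdot\nabla\zeta=0$. By \eqref{deriv}, $s\,\partial_s\Psi(b_s)$ is the error term in Lemma \ref{lem:ward}. Now
\[
|\nabla^jv|\le\frac{C|k|}{ns}\Big(\frac Ks\Big)^j,\qquad\|v\|_{W^{3,1}}\le\frac{C|k|K^3}{ns^2}.
\]
Proposition \ref{prop:stress}, with a partition of unity at scale $s/K$, bounds the stress term by $\tO(|k|K(ns^2/K^2)^{-c_0})$. Since $ns^2\ge L^2/C$, both errors are as claimed. For two bumps, use the average of the two numerators in the definition of $v$.

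If $d=1$, take $v=kxg_{z,s}(x)\,\sigma_{b_s}(x)^{-1}\tau(x)\,\vartheta(d_W/s)$ in the coordinates $(x,d_W)$. Apply Lemma \ref{lem:ward} to the corrected field $v^s$ from \eqref{correct}. It satisfies $|\nabla^jv^s|\le C|k|K(K/s)^j/n$ for $j\le3$. The measure $\nu[v^s]$ equals $s\,\partial_sb_s$ plus an area density of total variation $\bigO(|k|K^2s)$. Moreover
\[
\|v^s\|_{W^{3,1}}\le\frac{C|k|K^4}{ns},\qquad|\db v^s|\le\frac{C|k|K^3|d_W|}{ns^2}.
\]
Lemma \ref{lem:local}(c) and (d) now give $s\,\partial_s\Psi(b_s)=\tO\big(|k|K^4(\frac1{ns}+s)\big)=\tO(|k|K^4/L)$.
\end{proof}

\section{Exchange of particles}\label{sec:exch}

We now find how $\Psi$ changes when mass is added to the bulk or to a wall. We first add a large mass $k$, with an error $o(k)$. Convexity will then give the effect of a unit mass, with an error $o(1)$.

\subsection{Transplanting a piece of the gas}

Put $\alpha=c_0/5$ and $c_2=\alpha/2$.

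\begin{proposition}\label{prop:swap}
Consider two systems satisfying \emph{(A1)--(A3)}, with parameters $n$ and $n'\in[n,2n]$. For $i=1,2$, let $b_i$ be a regular background and $\omega^{(i)}$ a reference measure of system $i$. Suppose that the two reference measures have the same dimension $d$. If $a>0$ is fixed and $n^a\le k\le n^{a_0/2}$, then
\[
\Psi_1(b_1+k\omega^{(1)})-\Psi_1(b_1)=\Psi_2(b_2+k\omega^{(2)})-\Psi_2(b_2)+\tO(k^{1-c_2}).
\]
\end{proposition}

\begin{proof}
Define $L$ by $k=L^{d-\alpha}$, and pick $z_i\in\supp\omega^{(i)}$. We use coordinates $x+iy$ near $z_i$ in which $b_i$ has density close to $1$.
\begin{itemize}
\item If $d=2$, let $\epsilon_i=\rho_{b_i}(z_i)^{-1/2}$. Then $x+iy$ stands for $z_i+\epsilon_i(x+iy)$.
\item If $d=1$, let $\epsilon_i=\sigma_{b_i}(z_i)^{-1}$. Then $x+iy$ stands for the point with arclength coordinate $\epsilon_ix$ and with $d_W=\epsilon_iy$. Orient $W$ so that these coordinates preserve orientation.
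\end{itemize}
In both cases $\epsilon_1\asymp\epsilon_2$ and $\varphi_{b_i}(z_i)=-2\gamma\log\epsilon_i$. Denote the latter number by $\phi_i$.

In these coordinates, let $u$ be a radially decreasing cutoff that equals $1$ on $|z|\le L$, vanishes for $|z|\ge L+L^{1-2\alpha}$, and is smooth at scale $L^{1-2\alpha}$. Let $M=\int_{\R^d}u$. Define $\lambda<1$ by $(1-\lambda^d)M=k$, so that $1-\lambda\asymp L^{-\alpha}$. Put $u_\lambda=u(\cdot/\lambda)$.

Take the identity, with weight $1-u$ on each sheet, and the following three maps.
\begin{center}
\begin{tabular}{llll}
sheets&map&$\chi_a$&$\tilde\chi_a$\\ \hline
$1\to1$&$z\mapsto z/\lambda$&$u_\lambda$&$u$\\
$1\to2$&$z\mapsto z$&$u-u_\lambda$&$u-u_\lambda$\\
$2\to2$&$z\mapsto\lambda z$&$u$&$u_\lambda$
\end{tabular}
\end{center}
Thus a ring is removed from the first gas, whose core expands to fill the space. The core of the second gas contracts to make room for the ring.

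This is a rearrangement with $J=\bigO(L^{2\alpha})$ and $\varepsilon=\bigO(L/n)$. Its cost is $\bigO(L^{d-2\alpha})=\bigO(kL^{-\alpha})$. For $d=1$ we use here that only $\bigO(1)$ of the discs $4D_j$ meet $W$, and that the area part of $b(4B)$ is $\bigO(L^2/n)$.

For the three maps, $|\partial\Phi_a|$ equals $1/\lambda$, $\epsilon_2/\epsilon_1$ and $\lambda$, up to factors $1+\bigO(L/n)$. By Lemma \ref{lem:local}(a), on $\G$ the numbers $\int\chi_a\,dX$ equal $\lambda^dM$, $k$ and $M$, up to $\tO(J)$. The stress term in $R$ is $\tO(1)$. Hence on $\G$,
\[
R=2\gamma k\log\frac{\lambda\epsilon_2}{\epsilon_1}+\tO(J)=k(\phi_1-\phi_2)+\tO(kL^{-\alpha}).
\]

Let $g(x)=L^du(Lx)/M$. The densities of $b_i$ vary by a factor $1+\bigO(L\epsilon_i)$ over $B$. So the rearranged backgrounds agree, up to $\bigO(1)$ in total variation, with
\[
b_1'=b_1-kg_{z_1,\epsilon_1L},\qquad b_2'=b_2+kg_{z_2,\lambda\epsilon_2L}.
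\]
Lemma \ref{lem:glue} and \eqref{lip} give
\[
\log\frac{Z_1(b_1')\,Z_2(b_2')}{Z_1(b_1)\,Z_2(b_2)}\ge k(\phi_1-\phi_2)-\tO(kL^{-\alpha}).
\]
The densities of $b_i'$ and $b_i$ differ by a factor $1+\bigO(L^{-\alpha})$. So $\Ent_1+\Ent_2$ changes by $k(\phi_2-\phi_1)+\bigO(kL^{-\alpha})$, and $\Psi_1+\Psi_2$ decreases by at most $\tO(kL^{-\alpha})$.

Now apply Proposition \ref{prop:shrink} with $K=L^{2\alpha}$, for which $K^4L^{-2c_0}=L^{-2\alpha}$. We obtain
\[
\Psi_1(b_1-k\omega^{(1)})+\Psi_2(b_2+k\omega^{(2)})\ge\Psi_1(b_1)+\Psi_2(b_2)-\tO(k^{1-c_2}).
\]
Replacing $b_1$ by $b_1+k\omega^{(1)}$ gives one of the two required inequalities. Exchanging the systems gives the other.
\end{proof}

\subsection{Convexity in the number of particles}

\begin{proposition}\label{prop:convex}
There is $c_3=c_3(\beta)>0$ such that, for every regular $b$ and every reference measure $\omega$ of dimension $2$,
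\[
\Psi(b+2\omega)-2\Psi(b+\omega)+\Psi(b)\ge-\tO(n^{-c_3}).
\]
\end{proposition}

\begin{proof}
Let $L=n^a$ with $a=\min(a_0,\frac1{5+\beta})$, and let $r=Ln^{-1/2}$. Fix a profile $g$ independent of $n$ and write $g_z=g_{z,r}$. We insert one particle together with one unit of background, and average over the location:
\[
\Xi(X)=\iint\rho_b(z)^{\gamma-1}g_z(y)\,\frac{\W_{b+g_z}(X+\delta_y)}{\W_b(X)}\,d^2y\,d\omega(z).
\]
We claim that
\begin{equation}\label{moments}
\E_b\,\Xi^j=e^{\Psi(b+j\omega)-\Psi(b)}\big(1+\tO(L^{-2c_0})\big),\qquad j=1,2 .
\end{equation}
The proposition then follows from $(\E_b\Xi)^2\le\E_b\Xi^2$.

For $j=1$, regard $y$ as a point of the configuration. This gives
\[
\E_b\Xi=\int\rho_b(z)^{\gamma}\,\frac{Z(b+g_z)}{Z(b)}\cdot\frac{\E_{b+g_z}\int g_z\,dX}{\rho_b(z)}\,d\omega(z).
\]
The second quotient is $1+\tO(L^{-2})$ by Lemma \ref{lem:local}(a). Also $\Ent(b+g_z)-\Ent(b)=\gamma\log\rho_b(z)+\bigO(L^{-2})$. So Proposition \ref{prop:shrink} gives \eqref{moments} for $j=1$.

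For $j=2$, let $b''=b+g_z+g_{z'}$ and $\iota=I(\delta_y-g_z,\delta_{y'}-g_{z'})$. Since the energy is quadratic,
\[
\W_{b+g_z}(X+\delta_y)\,\W_{b+g_{z'}}(X+\delta_{y'})=\W_b(X)\,\W_{b''}(X+\delta_y+\delta_{y'})\,e^{\beta\iota}.
\]
Therefore
\[
\E_b\Xi^2=\iint\big(\rho_b(z)\rho_b(z')\big)^\gamma\,\frac{Z(b'')}{Z(b)}\,\Omega(z,z')\,d\omega(z)\,d\omega(z'),
\]
where
\[
\Omega(z,z')=\frac1{\rho_b(z)\rho_b(z')}\,\E_{b''}\sum_{y,y'\in X,\ y\ne y'}g_z(y)g_{z'}(y')e^{\beta\iota}.
\]
By Proposition \ref{prop:shrink}, the factor in front of $\Omega$ is $e^{\Psi(b+2\omega)-\Psi(b)}(1+\tO(L^{-2c_0}))$, uniformly in $z,z'$. It remains to show that $\Omega$ has mean $1+\tO(1/L)$.

If $|z-z'|\ge8r$, then $\iota=\bigO(r^2/|z-z'|^2)$. By Lemma \ref{lem:local}(a), $\Omega\lesssim1$ in this range, and $\Omega=1+\tO(L^{-2})$ if $|z-z'|\ge Lr$.

If $|z-z'|<8r$, then $e^{\beta\iota}\le C(r/|y-y'|)^\beta$. We show that
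\begin{equation}\label{pairs}
\E_{b''}\sum_{y\ne y'\in X\cap D(z,10r)}|y-y'|^{-\beta}\lesssim L^4n^{\beta/2}.
\end{equation}
For pairs with $|y-y'|\ge n^{-1/2}$ this follows from Lemma \ref{lem:local}(b). By \eqref{gnz}, the closer pairs contribute at most
\[
\E_{b''}\sum_{y\in X\cap D(z,10r)}\int_{|y'-y|<n^{-1/2}}|y-y'|^{-\beta}\Lambda(y',X)\,d^2y' .
\]
The integrand, multiplied by $e^{Cn|y'-y|^2}$, has a subharmonic logarithm in $y'$. So its integral over the disc is at most $C$ times its integral over the annulus $n^{-1/2}\le|y'-y|\le2n^{-1/2}$. Using \eqref{gnz} in the other direction, we get the bound $Cn^{\beta/2}\,\E_{b''}[X(D(z,11r))^2]$. This proves \eqref{pairs}.

It follows that $\Omega\lesssim L^\beta$ for all $z,z'$. The set $|z-z'|<Lr$ has measure $\bigO(L^4/n)$, so it contributes $\tO(L^{4+\beta}/n)=\tO(1/L)$.
\end{proof}

\subsection{The universal constants}

\begin{proposition}\label{prop:kappa}
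There are constants $\kappa_0,\kappa\in\R$ and $c>0$, depending only on $\beta$, such that the following hold for every regular $b$.
\begin{enumerate}
\item[(a)] $\Psi(b+\omega_i)-\Psi(b)=-\kappa_0+\bigO(n^{-c})$.
\item[(b)] If $W_j\subset\partial S_i$ and $t$ is real with $|t|\lesssim1$, then $\Psi(b+t(\varpi_j-\omega_i))-\Psi(b)=-\kappa t+\bigO(n^{-c})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k=\lfloor n^a\rfloor$ with $a=\min(a_0,c_3)/2$. Then $k^{16}\le n^{c_1}$ and $k^2\le n^{c_3}$. By Proposition \ref{prop:swap} there are numbers $\kappa_{1,n}$ and $\kappa_{2,n}$ such that
\begin{equation}\label{slope}
\Psi(b+k\omega)-\Psi(b)=-k\kappa_{d,n}+\tO(k^{1-c_2})
\end{equation}
for every regular $b$ and every reference measure $\omega$ of dimension $d$. The same $k$ and the same numbers serve for any other fixed system with parameter $n'\in[n,2n]$.

(a) By Proposition \ref{prop:convex}, the sequence $l\mapsto\Psi(b+l\omega_i)+\epsilon l^2$, $|l|\le k$, is convex for some $\epsilon=\tO(n^{-c_3})$. Its increment from $0$ to $1$ lies between its mean slopes on $[-k,0]$ and on $[0,k]$. By \eqref{slope},
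\begin{equation}\label{unit}
\Psi(b+\omega_i)-\Psi(b)=-\kappa_{2,n}+\tO(k^{-c_2}).
\end{equation}
So the left sides of \eqref{unit}, for any two systems with parameters $n\le n'\le2n$, differ by $\bigO(n^{-c})$. Take the two systems equal and sum over dyadic scales. This shows that the left side converges, at the rate $n^{-c}$. Taking them different shows that the limit depends only on $\beta$.

(b) Let $F(t)=\Psi(b+t(\varpi_j-\omega_i))-\Psi(b)$ for $|t|\le k$. By \eqref{slope},
\begin{equation}\label{ends}
F(\pm k)=\mp k(\kappa_{1,n}-\kappa_{2,n})+\tO(k^{1-c_2}).
\end{equation}
To see that $F$ is almost convex, we move the compensating charge close to the wall, where it costs almost no energy.

Let $\ell=k^{-2}$. Push $\varpi_j$ into $S$ along the normal by the distance $\ell y$, and average $y$ against a fixed smooth density on $[1,2]$. Call the result $\varpi'$, and let $\nu=\varpi_j-\varpi'$. The potential $U^\nu$ has modulus of continuity $Cr\log\frac1r$, so $I(\nu)\lesssim\ell$. Also $\|\varpi'\|_6\le Ck^{14}$, and $\omega_i-\varpi'$ is balanced. By Proposition \ref{prop:macro}(b),
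\[
F(t)=\Psi(b+t\nu)-\Psi(b)+\tO(1/k).
\]
Now
\[
\log\frac{Z(b+t\nu)}{Z(b)}+\frac\beta2t^2I(\nu)=\log\E_b\exp\Big(\beta t\int U^\nu d(X-b)\Big),
\]
and the right side is convex in $t$. The second derivative of $\Ent(b+t\nu)$ is $\bigO(1/(n\ell))=\bigO(\ell)$. So $F$ differs by $\tO(t^2k^{-2}+k^{-1})$ from a convex function that vanishes at $0$. With \eqref{ends} this gives
\[
F(t)=-t(\kappa_{1,n}-\kappa_{2,n})+\tO(k^{-c_2})\qquad\text{for }|t|\lesssim1 .
\]
The argument at the end of (a), applied to $F(1)$, finishes the proof.
\end{proof}

Part (b) holds for real $t$, whereas (a) concerns a whole unit of mass. This is why the potential drop at a wall is deterministic, while the charges of the components remain discrete.

\section{Proofs of Theorems \ref{thm:numbers} and \ref{thm:clt}}\label{sec:main}

Let $\kappa$ in \eqref{phi} be the constant of Proposition \ref{prop:kappa}. In this section $c$ may be decreased a bounded number of times.

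Since $\Sigma\subset D(0,\frac14)$, the definition of $\nu_x$ extends to all $x\in\R^p$: add multiples of the unweighted equilibrium measure of $S$. Put $\langle x,q\rangle=I(\nu_x,\nu_q)$ and $|x|_I^2=I(\nu_x)$. This is a scalar product on $\R^p$. If $t_i(x)$ is the value of $U^{\nu_x}$ on $S_i$, then $\langle x,q\rangle=\sum t_i(x)q_i$. Define $y\in\R^p$ by
\[
\beta\langle y,x\rangle=\int(\varphi_n+\kappa_0)\,d\nu_x\qquad\text{for all }x .
\]
Then $|y|\le C\log n$. Let
\[
\Pi(x)=\Psi\Big(n\mu+\sum x_i\omega_i\Big)-\Ent(n\mu)+\kappa_0\sum x_i .
\]
By Proposition \ref{prop:kappa}(a), used $\tO(1)$ times,
\begin{equation}\label{periodic}
\Pi(x)=\Pi(x')+\bigO(n^{-c})\qquad\text{if }x-x'\in\Z^p\text{ and }|x|,|x'|\lesssim1 .
\end{equation}

Choose $\chi_i\in C_c^\infty(D(0,\frac12))$ equal to $1$ on $V_i\cap\Sigma$ and to $0$ on $V_j\cap\Sigma$ for $j\ne i$. Given $f$, subtract a combination of the $\chi_i$ to get a function $f^\circ$ that equals $U^{\xi_f}$ on $S$. Put
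\[
u_x=f^\circ+\beta\sum t_i(x)\chi_i,\qquad\mathsf g(f)=\mathsf e_n(f)+\tfrac12\mathsf v(f).
\]

\begin{lemma}\label{lem:gc}
For $|x|\lesssim1$,
\[
\log Z(n\mu,u_x)=\mathsf g(f)+\frac\beta2|x|_I^2-\beta\langle y,x\rangle+\Pi(x)+\bigO(n^{-c}).
\]
\end{lemma}

\begin{proof}
On $S$ we have $u_x=\beta U^\nu$, where $\nu=\xi_f/\beta+\nu_x$. Let $S_{i(j)}$ be the component containing $W_j$. Write $\nu=\nu'+\nu''$ with
\[
\nu''=\sum_ix_i\omega_i+\sum_j\nu(W_j)\big(\varpi_j-\omega_{i(j)}\big).
\]
Then $\nu'$ is balanced and $b=n\mu+\nu''$ is regular. The potential $U^{\nu''}$ is smooth on $\Sigma$. So $u'=u_x-\beta U^{\nu''}$ is a tilt, and it equals $\beta U^{\nu'}$ on $S$. Completing the square gives
\[
\log Z(n\mu,u_x)=\log Z(b,u')+\frac\beta2I(\nu'')+\beta I(\nu',\nu'').
\]
Note that $\varphi_b=\varphi_{n\mu}+\tO(1/n)$. By Proposition \ref{prop:macro}(a),
\[
\log\frac{Z(b,u')}{Z(b)}=\int_0^1\E_{b,tu'}\int u'\,d(X-b)\,dt=\frac\beta2I(\nu')-\int\varphi_{n\mu}\,d\nu'+\bigO(n^{-c}).
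\]
By Proposition \ref{prop:kappa}(b), used once for each $W_j$,
\[
\log Z(b)=\Psi\Big(n\mu+\sum x_i\omega_i\Big)-\kappa\,\nu(W)-\Ent(n\mu)-\int\varphi_{n\mu}\,d\nu''+\bigO(n^{-c}).
\]
Adding the three formulas, we find
\[
\log Z(n\mu,u_x)=\frac\beta2I(\nu)-\int(\varphi_n+\kappa_0)\,d\nu+\Pi(x)+\bigO(n^{-c}).
\]
The lemma follows because $I(\xi_f,\nu_x)=0$ and $\xi_f(S)=0$.
\end{proof}

We now extract the individual particle numbers. Let $\mathbb L=\Z^p-(n\mu(S_i))_{i=1}^p$. For $q\in\mathbb L$, let $Z_q(f)$ be the contribution to $Z(n\mu,f)$ of the configurations with $n\mu(S_i)+q_i$ points in each $V_i$ and no other points. Define
\[
w_q=Z_q(f^\circ)\exp\Big(\frac\beta2|q+y|_I^2-\mathsf g(f)-\Pi_*\Big).
\]
Here $\Pi_*=\Pi(q_*+y)$, where $q_*$ is a point of $\mathbb L$ closest to the origin. Note that $\Pi_*$ does not depend on $f$.

Let $R\ge(\log n)^2$ be any fixed power of $\log n$. Take $x=q'+y$, where $q'\in\mathbb L$ and $|q'|\le2R$. Under $\PP_{n\mu,u_x}$, the event $\G$ forces all points into $\bigcup V_i$. By Lemma \ref{lem:local}(a) applied to the $\chi_i$, it also forces $|q|\le R'$, where $R'\ge R$ is another power of $\log n$. So, up to a negligible relative error,
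\[
Z(n\mu,u_x)=\sum_{|q|\le R'}Z_q(f^\circ)\,e^{\beta\langle x,q\rangle}.
\]
By Lemma \ref{lem:gc} and \eqref{periodic}, this reads
\begin{equation}\label{conv}
\sum_{|q|\le R'}w_q\,e^{-\frac\beta2|q-q'|_I^2}=1+\bigO(n^{-c})\qquad\text{for }|q'|\le2R .
\end{equation}
In the same way, the inequality $Z_q(f^\circ)e^{\beta\langle x,q\rangle}\le Z(n\mu,u_x)$ at $x=q+y$ shows that $w_q\le2$ for all $|q|\le R'$.

Consider the kernel $j\mapsto e^{-\frac\beta2|j|_I^2}$ on $\Z^p$, and let $\Sigma_0$ be its sum. Its Fourier series is real analytic, and it is positive by Poisson summation. So the kernel has a convolution inverse that decays exponentially and has sum $1/\Sigma_0$. Apply this inverse to the left side of \eqref{conv}, which is bounded on all of $\mathbb L$. The points $|q'|>2R$ contribute negligibly at $|q|\le R$. Hence $w_q=1/\Sigma_0+\bigO(n^{-c})$ for $|q|\le R$.

On each $V_i\cap\Sigma$ the function $f-f^\circ$ is constant, and $\int f^\circ d\nu_q=I(\xi_f,\nu_q)=0$. Therefore $Z_q(f)=Z_q(f^\circ)e^{\int f\,d\nu_q}$. We have shown that, for $|q|\le R$,
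\begin{equation}\label{final}
Z_q(f)=C_n\exp\Big(\mathsf g(f)-\frac\beta2I(\nu_q)+\int(f-\varphi_n)\,d\nu_q-\kappa_0\sum q_i\Big)\big(1+\bigO(n^{-c})\big),
\end{equation}
where $C_n$ depends neither on $f$ nor on $q$.

It remains to condition on $N=n$, which selects $q\in\mathbb L_n$. Let $R$ be a large enough power of $\log n$. By Lemmas \ref{lem:pot} and \ref{lem:local}(a), the terms with $|q|\le R$ make up all of $Z(n\mu,f)$ except a fraction $n^Ce^{-(\log n)^3}$. By \eqref{final} and the bound $|y|\le C\log n$, the terms with $q\in\mathbb L_n$ make up a fraction at least $e^{-C(\log n)^2}$. So the part of $Z(n\mu,f)$ with $N=n$ equals
\[
\sum_{q\in\mathbb L_n,\ |q|\le R}Z_q(f)
\]
up to a negligible relative error. The terms of $\Theta_n(f)$ with $|q|>(\log n)^2$ are relatively negligible too. Hence this part equals $C_ne^{\mathsf g(f)}\Theta_n(f)(1+\bigO(n^{-c}))$.

Dividing this expression by its value at $f=0$ gives \eqref{uncond}. Dividing $Z_q(0)$ by the same value gives \eqref{dg} and the last statement of Theorem \ref{thm:numbers}. The quotient $Z_q(f)/Z_q(0)$ gives \eqref{cond}. All estimates involve only finitely many derivatives of $f$. This finishes the proofs of Theorems \ref{thm:numbers} and \ref{thm:clt}.\qed

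\section{Proofs of Theorem \ref{thm:corr} and Corollary \ref{cor:ring}}\label{sec:corr}

\subsection{Proof of Theorem \ref{thm:corr}}

Let $\mathcal N$ be a centred Gaussian variable of variance $\mathsf v(f)$, independent of $Y_n$. Put $M_n=\mathsf e_n(f)+\mathcal N+\int f\,d\nu_{Y_n}$. The quadratic form that defines $Y_n$ does not depend on $n$. Hence $\E\,e^{t(M_n-\E M_n)}$ is bounded on compact sets of $t$, uniformly in $n$. By \eqref{uncond}, the entire functions
\[
t\mapsto\E_n\,e^{t(\fl_nf-\E M_n)}-\E\,e^{t(M_n-\E M_n)}
\]
are locally bounded and tend to zero on $\R$. By Vitali's theorem, their derivatives at $0$ tend to zero. Thus
\[
\Var(\fl_nf)=\mathsf v(f)+\Var\int f\,d\nu_{Y_n}+o(1).
\]
Let $x$ be as in \eqref{split}. Then $\frac1{2\pi}\int|\nabla f^S|^2=I(\xi_f)+I(\nu_x)$. Also $\int f\,d\nu_Y=I(\nu_x,\nu_Y)$, which has variance $I(\nu_x)/\beta$. It follows that
\[
\Var(\fl_nf)=\frac1{2\pi\beta}\int_\C|\nabla f^S|^2+\Var\int f\,d\nu_{Y_n}-\Var\int f\,d\nu_Y+o(1).
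\]
Polarize this identity, and let $f_1,f_2$ have disjoint supports. The covariance of $\fl_nf_1$ and $\fl_nf_2$ is then the left side in Theorem \ref{thm:corr}. Off $S$ we have $f_2^S(z)=\frac1{2\pi}\int_{\partial S}f_2(w)\,\partial_{\nn_w}G(z,w)\,|dw|$. Green's formula in $\C\setminus S$ gives
\[
\int_\C\nabla f_1^S\cdot\nabla f_2^S=-\frac1{2\pi}\iint_{\partial S\times\partial S}f_1(z)f_2(w)\,\partial_{\nn_z}\partial_{\nn_w}G(z,w)\,|dz||dw| .
\]
This proves the theorem.\qed

\subsection{Proof of Corollary \ref{cor:ring}}

For $q=(s,-s)$, the density $\sigma_q$ equals $\frac s{2\pi r_1}$ on $|z|=r_1$, equals $-\frac s{2\pi r_2}$ on $|z|=r_2$, and vanishes elsewhere. Hence $I(\nu_q)=\ell s^2$ and
\[
\int\varphi_n\,d\nu_q=2\gamma s\big(\langle\log\sigma\rangle_1-\langle\log\sigma\rangle_2\big).
\]
So the integer $j=n\mu(S_1)+(Y_n)_1$ has weights proportional to $e^{-\frac{\beta\ell}2(j-x_n)^2}$. By Poisson summation, $\sum_je^{-\frac{\beta\ell}2(j-x)^2}$ is a constant multiple of $\theta(x;\frac{2\pi i}{\beta\ell})$. Differentiating its logarithm twice gives
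\[
\Var\,(Y_n)_1=\frac1{\beta\ell}+4\pi^2\mathcal F_n,\qquad\text{while}\qquad\Var Y_1=\frac1{\beta\ell}.
\]
This accounts for the terms $\pm\mathcal F_n$.

For a strip of width $\ell$, consider two boundary points whose positions along the strip differ by $t$. The mixed normal derivative of the Green function is $\frac{\pi^2}{2\ell^2}\sinh^{-2}\frac{\pi t}{2\ell}$ if they lie on the same side, and $\frac{\pi^2}{2\ell^2}\cosh^{-2}\frac{\pi t}{2\ell}$ if they lie on opposite sides. The exponential map covers the annulus by this strip. Summing over the preimages gives the stated series.\qed

\end{document}
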